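# Positive total $\sigma_2$-curvature, and four-manifolds of definite Ricci curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We remove the hypothesis on the Yamabe invariant from a theorem of Chang, Gursky and Yang. On a closed four-manifold, every conformal class of positive total $\sigma_2$-curvature contains a smooth metric of definite Ricci curvature, and a Lipschitz metric with $\sigma_2=1$ in the viscosity sense. The latter cannot in general be taken $C^2$. These results follow from an integral criterion which holds in all dimensions $n\ge4$.

## Introduction

If the total curvature of a closed surface is not zero, then some conformal metric has Gauss curvature of one sign. The sign need not be known in advance. Our purpose is to prove a statement of the same kind in four dimensions.

All manifolds below are closed and connected unless otherwise indicated. Let
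$$A=\frac1{n-2}\Big(\mathrm{Ric}-\frac{R}{2(n-1)}\,g\Big)$$
be the Schouten tensor of $(M^n,g)$, and let $\sigma_2(A)=\frac12\big((\operatorname{tr}A)^2-|A|^2\big)$. When $n=4$,
$$8\pi^2\chi(M^4)=\frac14\int|W|^2dv+4\int\sigma_2(A)\,dv, \tag{0.1}$$
and each integral is conformally invariant.

Chang, Gursky and Yang [CGY-1] proved that if $\int\sigma_2(A_0)dv_0>0$ *and* the Yamabe invariant $Y(g_0)$ is positive, then $g_0$ is conformal to a metric with $\sigma_2(A)>0$. The Ricci tensor of such a metric is pinched:
$$0<R^{-1}\mathrm{Ric}<\tfrac12\,g. \tag{0.2}$$
In [CGY-2] they showed that one can arrange $\sigma_2(A)=1$.

Later extensions also assume positive scalar curvature. Gursky and Viaclovsky [GV-1] gave a second order proof and a one-parameter family of pinching results. Three-dimensional versions are due to Catino and Djadli [CD] and to Ge, Lin and Wang [GLW]. For $n\ge5$, see [GLW] and the recent work of Ge, Wang and Wei [GWW], where the hypothesis is a lower bound for $\int\sigma_2$ over all conformal metrics with $R>0$.

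However, $\sigma_2$ is an even function of $A$, and (0.2) makes sense when $R<0$. There is also evidence that the hypothesis $Y(g_0)>0$ should be dispensable. The theorem of [CGY-1] was motivated by Gursky's result that its hypotheses force $b_1=0$. For $Y(g_0)<0$, Gursky [G] proved a companion vanishing theorem for conformal vector fields, which is what the Bochner technique would give if the Ricci curvature were negative. Our main result is the following.

**Theorem A.** *Let $(M^4,g_0)$ satisfy $\int\sigma_2(A_0)\,dv_0>0$.*

(i) *There is a Lipschitz function $w$ such that $g=e^{2w}g_0$ satisfies $\sigma_2(A_g)=1$. If $Y(g_0)>0$, then $w$ is smooth. Otherwise $Y(g_0)<0$, and $w$ is a viscosity solution on the negative branch (see Section 1c).*

(ii) *For every $\varepsilon>0$ there is a smooth conformal metric whose scalar curvature vanishes nowhere, and which satisfies*
$$0<R^{-1}\mathrm{Ric}<\big(\tfrac12+\varepsilon\big)g,\qquad \sigma_2(A)>-\varepsilon R^2 .$$

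By (0.1) this gives

**Corollary B.** *If $\frac14\int|W_0|^2dv_0<8\pi^2\chi(M^4)$, then $g_0$ is conformal to a smooth metric with either $\mathrm{Ric}>0$ or $\mathrm{Ric}<0$.*

The loss of regularity in (i) and the $\varepsilon$ in (ii) are unavoidable. In Section 6 we construct conformal classes with $\int\sigma_2>0$ in which no $C^2$ metric satisfies $\sigma_2(A)>0$, and none satisfies (0.2).

For $Y(g_0)>0$ we quote [CGY-1] and [CGY-2]. The remaining case is an instance of a theorem which is not confined to dimension four. Given $(M^n,g_0)$, let
$$M_+=\{x\in M:\ \sigma_2(A_0)>0\ \text{ and }\ R_0>0\ \text{ at }x\}.$$

**Theorem C.** *Let $n\ge4$, and suppose that*
$$\int_{M\setminus M_+}\sigma_2(A_0)\,dv_0>0. \tag{0.3}$$

(i) *The equation $\sigma_2(A_g)=1$, $g=e^{2w}g_0$, has a Lipschitz viscosity solution on the negative branch.*

(ii) *For every $\varepsilon>0$ there is a smooth conformal metric with $R<0$, $\sigma_2(A)>-\varepsilon R^2$ and $R^{-1}\mathrm{Ric}<(\frac12+\varepsilon)g$. If $n=4$, it can be chosen so that also $\mathrm{Ric}<0$.*

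In particular, it suffices that one metric in the conformal class has $R\le0$ and $\int\sigma_2>0$, although this integral is not conformally invariant when $n\ge5$. Condition (0.3) resembles Demailly's Morse integral criterion in complex geometry [D]. Its inequality must be strict, and for $n\ge5$ the set $M_+$ cannot be included in the integral (Section 6).

To our knowledge, earlier results for $\sigma_2$ on the negative branch over closed manifolds all start from a pointwise hypothesis. Gursky and Viaclovsky [GV-2] solved uniformly elliptic modifications of the equation, given an admissible background metric. Li and Nguyen [LN] obtained a Lipschitz viscosity solution when $\sigma_2(A_0)>0$ and $R_0<0$ everywhere. Yuan [Yu] deformed quasi-negative Ricci curvature conformally to negative Ricci curvature. The examples of Section 6 show that Theorem C applies to conformal classes containing no metric to which [LN] applies. On manifolds with boundary the situation is different: Duncan and Nguyen [DN] showed that for $n\ge4$ complete solutions exist without any curvature hypothesis.

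Let us describe the proof. There are two difficulties. The first is that $\int\sigma_2$ varies when $n\ge5$. We deal with this in Section 2 by setting up a path of regularized equations along which the conformal factor can only decrease. Where it has decreased appreciably, the equation bounds $\sigma_2$ from above, and the first variation formula then shows that little of $\int\sigma_2$ is lost. The modification of the operator by a trace term comes from [GV-1], [GV-2]. The use of $e^{Nw}$ as a penalty is familiar from Berman's construction of envelopes [B].

The second difficulty is that, without an admissible background metric, the maximum principle gives no lower bound for the conformal factor. In Section 3 we prove a Lipschitz estimate which needs neither such a bound nor uniform ellipticity. We solve the regularized equation in Section 4, pass to the limit in Section 5, and give the examples in Section 6.

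## 1. Background

Throughout, $n\ge4$. Norms, traces and derivatives refer to $g_0$, except that the curvature quantities of a metric $g$ are computed with $g$.

**a. The algebra of $\sigma_2$.** For a symmetric two-tensor $X$ with trace-free part $\mathring X$,
$$2\sigma_2(X)=(\operatorname{tr}X)^2-|X|^2=\tfrac{n-1}{n}(\operatorname{tr}X)^2-|\mathring X|^2. \tag{1.1}$$
For a covector $\xi$ put $Q(\xi)=\frac12|\xi|^2g_0-\xi\otimes\xi$. Since $n-2\ge\sqrt n$,
$$\operatorname{tr}Q(\xi)\ge|Q(\xi)|. \tag{1.2}$$
Note that $\langle F,Q(\xi)\rangle\ge0$ for all $\xi$ if and only if $F\le\frac12(\operatorname{tr}F)g_0$.

**Lemma 1.1.** (i) *Suppose $\operatorname{tr}U>0$ and $2\sigma_2(U)=1$, and let $S=(\operatorname{tr}U)g_0-U$. Then $\langle S,X\rangle\ge0$ whenever $\operatorname{tr}X\ge|X|$. Moreover,*
$$0<S\le\tfrac12(\operatorname{tr}S)g_0,\qquad 2\sigma_2(X)\le\langle S,X\rangle^2\quad\text{for all }X.$$

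(ii) *Let $n=4$ and $\rho(X)=2\lambda_{\min}(X)+\operatorname{tr}X$. Then $2\sigma_2(X)\le\rho(X)\operatorname{tr}X$.*

*Proof.* (i) We have $\operatorname{tr}U>|U|$ and $\langle S,X\rangle=\operatorname{tr}U\operatorname{tr}X-\langle U,X\rangle$. This gives the first assertion and $S>0$, and the upper bound for $S$ follows from (1.2). The last inequality is the reverse Cauchy–Schwarz inequality for the Lorentzian form (1.1), for which $U$ is a unit timelike vector.

(ii) (Compare [CGY-1, Lemma 1.2].) With $\lambda=\lambda_{\min}(X)$ and $\sigma=\operatorname{tr}X$,
$$\rho(X)\sigma-2\sigma_2(X)=2\lambda\sigma+|X|^2\ge2\lambda\sigma+\lambda^2+\tfrac13(\sigma-\lambda)^2=\tfrac13(2\lambda+\sigma)^2.\qquad\square$$

**b. Conformal changes of metric.** If $g=e^{2w}g_0$, then $-A_g$ equals
$$B=B[w]=\nabla^2w+Q(dw)-A_0.$$
Consequently
$$\sigma_2(A_g)=e^{-4w}\sigma_2(B),\quad R_g=-2(n-1)e^{-2w}\operatorname{tr}B,\quad -\mathrm{Ric}_g=(n-2)B+(\operatorname{tr}B)g_0. \tag{1.3}$$

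**Lemma 1.2** (see [V]). *Along a path $g_t=e^{2w_t}g_0$,*
$$\frac d{dt}\int\sigma_2(A_t)\,dv_t=(n-4)\int\sigma_2(A_t)\,\dot w_t\,dv_t .$$

*Proof.* Computing in $g_t$, the derivative of $\sigma_2(A)$ is $-4\dot w\,\sigma_2(A)-\langle(\operatorname{tr}A)g-A,\nabla^2\dot w\rangle$, and that of $dv$ is $n\dot w\,dv$. The tensor $(\operatorname{tr}A)g-A$ has zero divergence by the Bianchi identity. $\square$

**c. Elliptic equations.** Following [Li] and [LN], we call a continuous function $w$ a *viscosity solution of $\sigma_2=1$ on the negative branch* if the following holds whenever $\varphi\in C^2$ and $\varphi(x)=w(x)$. The quantity
$$\operatorname{tr}B[\varphi]-\sqrt{|B[\varphi]|^2+2e^{4\varphi}} \tag{1.4}$$
is nonnegative at $x$ if $\varphi\ge w$ near $x$, and nonpositive at $x$ if $\varphi\le w$ near $x$. By (1.3), the quantity (1.4) is nonnegative exactly when $e^{2\varphi}g_0$ has $R<0$ and $\sigma_2(A)\ge1$. It vanishes exactly when $R<0$ and $\sigma_2(A)=1$.

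We will use the Evans–Krylov theorem in the form due to Safonov and Caffarelli.

**Proposition 1.3** ([Sa]; [CC, Chapters 6 and 8]). *Let $\Phi(x,X)$ be defined for $x$ in the unit ball of $\mathbb R^n$, and be concave and uniformly elliptic in the symmetric matrix $X$. There is an $\alpha\in(0,\frac12]$, depending only on $n$ and the ellipticity constants, with the following property. If*
$$|\Phi(x,0)|\le K_1,\qquad|\Phi(x,X)-\Phi(y,X)|\le(K|X|+K_1)|x-y|^\alpha, \tag{1.5}$$
*then smooth solutions of $\Phi(x,D^2u)=0$ satisfy $\|u\|_{C^{2,\alpha}}\le C(\sup|u|+K_1)$ on the ball of radius $\frac12$. The constant $C$ depends only on $n$, $K$ and the ellipticity constants.*

Suppose now that $\Phi(x,B[w])=0$ on $M$, where $\Phi$ satisfies these hypotheses in a fixed finite atlas, and that $|\nabla w|\le K$. In a chart, $B[w]=D^2w+Z$ with $|Z|\le C$ and $[Z]_\alpha\le C(1+[\nabla w]_\alpha)$. Applying Proposition 1.3 and absorbing $[\nabla w]_\alpha$ by interpolation, we get
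$$\|w-\max w\|_{C^{2,\alpha}(M)}\le C(1+K_1), \tag{1.6}$$
with $C$ independent of $K_1$.

## 2. The regularized equation

We assume (0.3) from now until the proof of Theorem C is complete. After multiplying $g_0$ by a constant, we may suppose that the integral in (0.3) exceeds $\operatorname{vol}(g_0)$. By (1.1), the function $\sigma_2(A_0)\mathbf 1_{M_+}$ is continuous. We can therefore fix a smooth function $\kappa>0$ such that
$$\kappa^2>2\sigma_2(A_0)\mathbf 1_{M_+},\qquad\delta:=\int\Big(\sigma_2(A_0)-1-\frac{\kappa^2}2\Big)dv_0>0. \tag{2.1}$$

**Lemma 2.1.** *There is a smooth tensor field $S$, of the form in Lemma 1.1(i) at each point, with $\langle S,A_0\rangle<\kappa$.*

*Proof.* Define a smooth function $\lambda$ by
$$\operatorname{tr}A_0+n\lambda=\Big(\tfrac n{n-1}\big(|\mathring A_0|^2+\kappa^2\big)\Big)^{1/2}.$$
At each point either $\operatorname{tr}A_0\le0$ or $2\sigma_2(A_0)<\kappa^2$, so $\lambda>0$. The tensor $U=\kappa^{-1}(A_0+\lambda g_0)$ has $\operatorname{tr}U>0$ and $2\sigma_2(U)=1$. For the corresponding $S$ we have $\langle S,U\rangle=1$, and hence $\langle S,A_0\rangle=\kappa-\lambda\operatorname{tr}S<\kappa$. $\square$

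Our equation is built from two operators. The first is affine:
$$\ell(x,X)=\langle S,X\rangle+\kappa,\qquad h(x):=\ell(x,-A_0)>0.$$
The second depends on $\varepsilon\in(0,1]$:
$$f(X)=\begin{cases}(1+\varepsilon)\operatorname{tr}X-\sqrt{|X|^2+2},&n\ge5,\\[2pt] \min\big\{(1+\varepsilon)\operatorname{tr}X-\sqrt{|X|^2+2},\ \rho(X)\big\},&n=4.\end{cases}$$
The function $f$ is concave, Lipschitz and $O(n)$-invariant, and $f(2X)\ge2f(X)$. For $Z\ge0$ and $c\ge0$,
$$\begin{gathered}\varepsilon\operatorname{tr}Z\le f(X+Z)-f(X)\le3\operatorname{tr}Z,\\ f(X+cg_0)\ge f(X)+2c,\qquad f(X+Q(\xi))\ge f(X).\end{gathered} \tag{2.2}$$
For the expression containing the square root, these inequalities follow from (1.2) and the fact that $\sqrt{|X|^2+2}$ is $1$-Lipschitz. For $\rho$, the last one holds because $\rho$ is superadditive and $\rho(Q(\xi))=0$; the others are immediate.

Let $N\ge1$. Convolving $f$ with a radial mollifier, we obtain a smooth, concave, $O(n)$-invariant function $f_N$ which satisfies (2.2) and $f-\frac1N\le f_N\le f$. Likewise, let $\zeta_N$ be a mollification of $\min\{y,0\}$ which agrees with it for $|y|\ge\frac1N$. Define
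$$G_t(x,X)=\ell(x,X)+\zeta_N\big(f_N(X)+t-\ell(x,X)\big).$$
Then $G_t$ is smooth, concave in $X$ and nondecreasing in $t$, and
$$\min\{\ell,f+t\}-\tfrac2N\le G_t\le\min\{\ell,f+t\}. \tag{2.3}$$
Its derivative with respect to $X$ is
$$F=\mu S+(1-\mu)Df_N,\qquad\mu=1-\zeta_N'\in[0,1]. \tag{2.4}$$
Thus $G_t$ is uniformly elliptic, with constants independent of $N$ and $t$.

Fix $T>0$, independent of $\varepsilon$ and $N$, such that $f_N(-A_0)+T\ge h+1$. The regularized equation is
$$G_t(x,B[w])=h\,e^{Nw},\qquad0\le t\le T. \tag{$*$}$$
At $t=T$ it is solved by $w=0$. At $t=0$, any solution has $f(B[w])>0$, which is the inequality needed for Theorem C(ii).

From now on $C$ denotes constants depending only on $g_0$ and $\kappa$, while $C_\varepsilon$ may also depend on $\varepsilon$. Neither depends on $N$ or $t$.

## 3. The regularized equation: *a priori* estimates

We will need the Lipschitz estimate for two different equations, so we state it in terms of linear inequalities. Subscripts on $w$ denote covariant derivatives in an orthonormal frame.

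**Theorem 3.1.** *Let $w\in C^\infty(M)$, $B=B[w]$ and $\Lambda\ge1$. Suppose there is a symmetric tensor field $F$ such that*

(a) $0\le F\le\frac12(\operatorname{tr}F)g_0$ *and* $\Lambda^{-1}\le\operatorname{tr}F\le\Lambda$;

(b) $|\langle F,B\rangle|\le\Lambda$;

(c) $F_{ij}w_k\nabla_kB_{ij}\ge-\frac12F_{ij}w_{ik}w_{jk}-\Lambda(1+|\nabla w|^3)$.

*Then $|\nabla w|\le C(g_0,\Lambda)$.*

Let $\omega=\max w-\min w$. We first bound the gradient by a power of $\omega$, and then bound $\omega$ by the logarithm of the gradient. In the two lemmas, constants depend on $g_0$ and $\Lambda$. Given a unit vector $\nu$, we write
$$p=F(\nu,\nu),\qquad q=\langle F,Q(\nu)\rangle.$$
By (a), we have $p,q\ge0$ and $p+q=\frac12\operatorname{tr}F\ge(2\Lambda)^{-1}$.

**Lemma 3.2.** $|\nabla w|\le C_1(1+\omega)^2$.

*Proof.* Let $s=|\nabla w|^2$ and $z=1+\max w-w$, so that $1\le z\le1+\omega$. We work at a maximum point of $s/z$, where we may assume $s\ge1$, and we take $\nu=\nabla w/|\nabla w|$. The first and second derivative tests for $\log s-\log z$ give
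$$w_{ik}w_k=-\frac s{2z}w_i,\qquad0\ge\frac1sF_{ij}s_{ij}+\frac1zF_{ij}w_{ij}. \tag{3.1}$$
The first of these implies
$$w_k\nabla_kQ(dw)=-\frac sz\,Q(dw),\qquad F_{ij}w_{ik}w_{jk}\ge\frac{s^2p}{4z^2}.$$
Commuting derivatives and using the definition of $B$,
$$s_{ij}=2w_{ik}w_{jk}+2w_k\nabla_kB_{ij}+\frac{2s}zQ(dw)_{ij}+O(s).$$
Hence, by (c),
$$F_{ij}s_{ij}\ge\frac{s^2p}{4z^2}+\frac{2s^2q}z-Cs^{3/2}.$$
By (b), $F_{ij}w_{ij}\ge-sq-C$. Substituting both inequalities into (3.1),
$$0\ge\frac{sp}{4z^2}+\frac{sq}z-C\sqrt s\ge\frac s{8\Lambda z^2}-C\sqrt s.$$
Thus $s\le Cz^4$ at this point. It follows that $s/z\le C(1+\omega)^3$ on $M$, which proves the lemma. $\square$

**Lemma 3.3.** $\omega\le C+C\log(1+\omega)$.

*Proof.* Let $d$ be the distance from a maximum point of $w$, let $D$ be the diameter of $M$, and put $r=C_1^{-1}(1+\omega)^{-2}$. By Lemma 3.2, $w\ge\max w-1$ on $\{d\le r\}$. We may assume that this set is not all of $M$.

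By Hessian comparison and Calabi's device [Ca], there is a constant $a=a(g_0)>0$ with the following property. Near any point $x$ with $d(x)>0$ there is a smooth function $\tilde d\ge d$ such that, at $x$,
$$\tilde d=d,\qquad\nu:=\nabla\tilde d\ \text{ is a unit vector},\qquad\nabla^2\tilde d\le\big(d^{-1}+a\big)(g_0-\nu\otimes\nu).$$
Let $y(\tau)=K\tau^{-1}e^{-(a+1)\tau}$, so that $-y'=(\tau^{-1}+a+1)y$. Take $K$ large enough that $y\ge2\tau^{-1}+2a+1$ on $(0,D]$.

Consider the function $w+\int_r^dy(\tau)\,d\tau$ on $\{d\ge r\}$, and suppose its minimum is attained at a point $x$ with $d(x)>r$. It still has a local minimum at $x$ when $d$ is replaced by $\tilde d$. Therefore, at $x$,
$$\nabla w=-y\nu,\qquad\nabla^2w\ge-y'\,\nu\otimes\nu-y\big(d^{-1}+a\big)(g_0-\nu\otimes\nu).$$
Since $\operatorname{tr}F-p=p+2q$, this gives
$$\langle F,B\rangle\ge py+qy\big(y-2d^{-1}-2a\big)-C\ge\frac{y(D)}{2\Lambda}-C,$$
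where $C$ does not depend on $K$. For $K=K(g_0,\Lambda)$ large, this contradicts (b).

The minimum is therefore attained on $\{d=r\}$. Hence $\omega\le1+K\log(D/r)$, and the lemma follows. $\square$

*Proof of Theorem 3.1.* Lemma 3.3 bounds $\omega$, and Lemma 3.2 then bounds $|\nabla w|$. $\square$

**Proposition 3.4.** *If $w\le0$ is a smooth solution of $(*)$ for some $t\in[0,T]$, then*
$$|\nabla w|\le C,\qquad\|w-\max w\|_{C^{2,\alpha}}\le C_\varepsilon N^{1/2},$$
*where $\alpha\in(0,\frac12]$ is independent of $N$ and $t$.*

*Proof.* We apply Theorem 3.1 with $F$ given by (2.4). Condition (a) follows from Lemma 1.1(i) and (2.2).

For (b), concavity gives
$$G_t(2B)-G_t(B)\le\langle F,B\rangle\le G_t(B)-G_t(0).$$
Here $0<G_t(B)\le\max h$ and $G_t(0)\ge-4$. By (2.3), $\ell(B)>0$ and $f(B)>-t$. Hence $\ell(2B)>-\kappa$ and $f(2B)+t>-T$, so that $G_t(2B)\ge-C$. This proves (b).

For (c), we differentiate $(*)$:
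$$F_{ij}\nabla_kB_{ij}=-\mu\big(\langle\nabla_kS,B\rangle+\nabla_k\kappa\big)+e^{Nw}\big(\nabla_kh+Nhw_k\big).$$
After contraction with $w_k$, the term containing the factor $N$ is nonnegative. Thus
$$F_{ij}w_k\nabla_kB_{ij}\ge-C\mu|\nabla w||\nabla^2w|-C(1+|\nabla w|^3).$$
Since $F\ge\mu S\ge C^{-1}\mu g_0$, condition (c) follows from Young's inequality. This proves the gradient bound.

Finally, $he^{Nw}$ is bounded by $C$ and its gradient by $CN$, so its $C^\alpha$ norm is at most $CN^{1/2}$. The operator $\Phi(x,X)=G_t(x,X)-he^{Nw(x)}$ therefore satisfies (1.5) with $K=C$ and $K_1=CN^{1/2}$. The second estimate follows from (1.6). $\square$

## 4. The regularized equation: existence

**Theorem 4.1.** *Given $\varepsilon\in(0,1]$, if $N$ is sufficiently large then $(*)$ has a smooth solution at $t=0$ with $-1<\max w\le0$.*

We use the continuity method. The linearization $\mathcal L$ of $(*)$ is uniformly elliptic, and its zeroth order coefficient is $-Nhe^{Nw}<0$. Hence $\mathcal L:C^{2,\alpha}\to C^\alpha$ is invertible. Let $I\subset[0,T]$ be the maximal interval containing $T$ on which there is a $C^1$ curve $w_t$ of solutions with $w_T=0$. By the implicit function theorem, $I$ is open in $[0,T]$. By Schauder theory, each $w_t$ is smooth.

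Differentiating $(*)$ in $t$ gives $\mathcal L\dot w_t=-\zeta_N'\le0$. By the maximum principle,
$$\dot w_t\ge0,\qquad\text{and so}\qquad w_t\le0\quad(t\in I). \tag{4.1}$$
In particular, Proposition 3.4 applies to $w_t$. It remains to prevent $w_t$ from tending to $-\infty$.

**Lemma 4.2.** *For $t\in I$,*
$$\sigma_2(B[w_t])\le1+\frac{\kappa^2}2+C_\varepsilon N^{1/2}\Big(e^{Nw_t}+\frac1N\Big).$$

*Proof.* Let $\eta=he^{Nw_t}+\frac2N$, so that $\eta\le C$. By Proposition 3.4, it suffices to show that
$$2\sigma_2(B)\le2+\kappa^2+C\eta(1+|B|).$$
We work at a point where $\sigma_2(B)>0$, so that $|\operatorname{tr}B|>|B|$. By (2.3), $\langle S,B\rangle>-\kappa$. Since $t\ge0$, (2.3) also shows that either $\ell(B)\le\eta$ or $f(B)\le\eta$.

If $\operatorname{tr}B<0$, then $\langle S,B\rangle\le0$ by Lemma 1.1(i). If $\ell(B)\le\eta$, then $\langle S,B\rangle\le\eta$. In both cases
$$2\sigma_2(B)\le\langle S,B\rangle^2\le\kappa^2+\eta^2.$$

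In the remaining case $\operatorname{tr}B>0$ and $f(B)\le\eta$. One possibility is that $\operatorname{tr}B-\sqrt{|B|^2+2}\le\eta$. Multiplying by $\operatorname{tr}B+\sqrt{|B|^2+2}$ then gives $2\sigma_2(B)\le2+C\eta(1+|B|)$. The other possibility is that $n=4$ and $\rho(B)\le\eta$. Then $2\sigma_2(B)\le\eta\operatorname{tr}B$ by Lemma 1.1(ii). $\square$

The next lemma is where the integral hypothesis enters.

**Lemma 4.3.** *If $N$ is sufficiently large, then $\max w_t>-1$ for all $t\in I$.*

*Proof.* Put $m=n-4$, and write the right-hand side in Lemma 4.2 as $\theta(x,w_t)$. By Lemma 1.2 and (1.3),
$$\int\sigma_2(A_0)\,dv_0=\int\sigma_2(B[w_t])e^{mw_t}dv_0+m\int_t^T\!\!\int\sigma_2(B[w_\tau])e^{mw_\tau}\dot w_\tau\,dv_0\,d\tau.$$
Since $m\dot w_\tau\ge0$ by (4.1), we may insert Lemma 4.2 and substitute $z=w_\tau(x)$:
$$\int\sigma_2(A_0)\,dv_0\le\int\Big[\theta(x,w_t)e^{mw_t}+m\int_{w_t}^0\theta(x,z)e^{mz}dz\Big]dv_0.$$
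Now
$$e^{mw_t}+m\int_{w_t}^0e^{mz}dz=1,\qquad m\int_{w_t}^0e^{(N+m)z}dz\le\frac mN.$$
If $\max w_t\le-1$, it follows from (2.1) that
$$0<\delta\le C_\varepsilon N^{1/2}\Big(e^{-N}+\frac{m+1}N\Big).$$
This is false for large $N$. $\square$

*Proof of Theorem 4.1.* Fix $N$ as in Lemma 4.3. By Proposition 3.4 the $w_t$ are bounded in $C^{2,\alpha}$, and hence in every $C^k$. Being monotone in $t$, they converge smoothly to a solution as $t\downarrow\inf I$. The implicit function theorem continues the curve through this solution. Thus $I=[0,T]$. $\square$

*Proof of Theorem C(ii).* We may assume $\varepsilon\le1$. Let $w$ be given by Theorem 4.1, and let $g=e^{2w}g_0$. By (2.3) we have $f(B)>0$, so
$$(1+\varepsilon)\operatorname{tr}B>\sqrt{|B|^2+2}. \tag{4.2}$$
Therefore $\operatorname{tr}B>0$, $\ 2\sigma_2(B)>-3\varepsilon(\operatorname{tr}B)^2$, and $B<(1+\varepsilon)(\operatorname{tr}B)g_0$. By (1.3), these imply $R<0$, $\ \sigma_2(A)>-\varepsilon R^2$, and $R^{-1}\mathrm{Ric}<\frac{1+\varepsilon}2g$. When $n=4$ we also have $\rho(B)>0$, which says that $\mathrm{Ric}<0$. $\square$

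## 5. Passing to the limit

We now deform the metrics just constructed to solutions of the equation studied in [GV-2]. The point is that the resulting bounds do not depend on $\varepsilon$.

**Proposition 5.1.** *For each $\varepsilon\in(0,1]$ there is a smooth solution $v_\varepsilon$ of*
$$(1+\varepsilon)\operatorname{tr}B[v]=\sqrt{|B[v]|^2+2e^{4v}} \tag{5.1}$$
*with $|v_\varepsilon|+|\nabla v_\varepsilon|\le C$.*

*Proof.* Let $w$ be as in Theorem 4.1. For $0\le\tau\le1$ set
$$\psi_0=e^{-4w}\big((1+\varepsilon)^2(\operatorname{tr}B[w])^2-|B[w]|^2\big),\qquad\psi_\tau=(1-\tau)\psi_0+2\tau.$$
By (4.2) and $w\le0$, we have $\psi_0>2$. Consider the equations
$$(1+\varepsilon)\operatorname{tr}B[v]=P,\qquad P:=\sqrt{|B[v]|^2+\psi_\tau e^{4v}}. \tag{5.2}$$
At $\tau=0$, $v=w$ is a solution. The linearization $\mathcal L$ has leading coefficient
$$F=(1+\varepsilon)g_0-P^{-1}B\ge\varepsilon g_0$$
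and a negative zeroth order coefficient, so it is invertible.

Along the resulting curve of solutions, $\mathcal L\dot v=\dot\psi_\tau e^{4v}/(2P)\le0$. Hence $v\ge w$, and $\max v>-1$. At a maximum point of $v$ we have $\operatorname{tr}B\le-\operatorname{tr}A_0$, so (5.2) gives $\sqrt2\,e^{2v}\le2|\operatorname{tr}A_0|$ there. Thus
$$-1<\max v\le C. \tag{5.3}$$

We next check the hypotheses of Theorem 3.1. Condition (a) follows from (1.2), because $|P^{-1}B|<1$. Conditions (b) and (c) follow from
$$0\le\langle F,B\rangle=P^{-1}\psi_\tau e^{4v}\le\sqrt{\psi_\tau}\,e^{2v},$$
$$F_{ij}v_k\nabla_kB_{ij}=\frac{e^{4v}}{2P}\big(\langle\nabla\psi_\tau,\nabla v\rangle+4\psi_\tau|\nabla v|^2\big)\ge-e^{2v}\big|\nabla\sqrt{\psi_\tau}\big|\,|\nabla v|.$$
Together with (5.3), this bounds $\|v\|_{C^1}$ in terms of $g_0$ and $\|\sqrt{\psi_\tau}\|_{C^1}$ alone.

For fixed $\varepsilon$, the higher derivatives are controlled by (1.6) and Schauder theory, so the curve reaches $\tau=1$. There $\psi_1=2$, and the $C^1$ bound is independent of $\varepsilon$. $\square$

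*Proof of Theorem C(i).* Along a sequence $\varepsilon\to0$, the $v_\varepsilon$ converge uniformly to a Lipschitz function $v$. Suppose $\varphi\in C^2$ touches $v$ from above at $x$. After adding a quartic term, we may assume the contact is strict. Then $v_\varepsilon-\varphi$ has local maxima at points $x_\varepsilon\to x$, and $B[\varphi]\ge B[v_\varepsilon]$ at these points. By (5.1) and ellipticity,
$$(1+\varepsilon)\operatorname{tr}B[\varphi]\ge\sqrt{|B[\varphi]|^2+2e^{4v_\varepsilon}}\qquad\text{at }x_\varepsilon.$$
In the limit, (1.4) is nonnegative at $x$. Contact from below is treated in the same way. $\square$

*Proof of Theorem A.* If $Y(g_0)>0$, then by [CGY-1] and [CGY-2] there is a smooth conformal metric with $R>0$ and $\sigma_2(A)=1$, and it satisfies (0.2).

If $Y(g_0)=0$, there is a scalar-flat conformal metric. It has $\sigma_2(A)\le0$ by (1.1), which contradicts the hypothesis because $\int\sigma_2$ is conformally invariant.

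If $Y(g_0)<0$, we may replace $g_0$ by a conformal metric of negative scalar curvature. Then $M_+$ is empty, (0.3) holds, and Theorem C applies. $\square$

## 6. Examples

We first show that the conclusions cannot be strengthened to those of [CGY-1].

**Proposition 6.1.** *For each $n\ge4$ there is a locally conformally flat manifold $(M^n,g_0)$ which satisfies (0.3), and hence $\int\sigma_2(A_0)dv_0>0$, with the following property. No $C^2$ conformal metric has $R\neq0$ and $R^{-1}\mathrm{Ric}<\frac12g$ everywhere. In particular, none has $\sigma_2(A)>0$ everywhere.*

The proof transfers to closed manifolds the Morse index argument which Fang and Gursky [FG] used for the $\sigma_k$-Loewner–Nirenberg problem. Nonsmooth solutions of that problem were first found in [LN].

*Proof.* Fix a closed hyperbolic $n$-manifold containing an embedded ball of radius $2r$. By residual finiteness it has finite covers $X=\mathbb H^n/\Gamma$ of arbitrarily large volume, and each contains a copy of this ball. Remove the concentric ball of radius $r$. Make a fixed radial conformal change in the remaining annulus, so that the metric is cylindrical near the boundary. Let $(M,g_0)$ be the double.

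The annuli contribute a fixed amount to (0.3), while the rest of $M$ has $R_0<0$ and $\sigma_2(A_0)=n(n-1)/8$. So (0.3) holds when $X$ is large. In particular $Y(g_0)<0$, by Theorem C(ii).

View $\mathbb H^n$ as a ball in the round sphere $(S^n,g_S)$. Let $\Sigma$ be the boundary of one lift of the deleted ball, and let $\iota$ be the inversion in $\Sigma$. Let $E$ be $\mathbb H^n$ with all lifts of the deleted ball removed. By the Klein combination theorem (see [Ma]), the images of $E$ under $\langle\Gamma,\iota\rangle=\Gamma*\mathbb Z_2$ tile a domain $\Omega$. The manifold $M$ is conformally $\Omega/\Gamma'$, where $\Gamma'$ is the kernel of the projection onto $\mathbb Z_2$. We have
$$\Sigma\subset\Omega\subset\mathbb H^n\cap\iota(\mathbb H^n).$$
The last set is a spherical shell whose $(n-1)$-st homology is generated by $\Sigma$. Therefore $H_{n-1}(\Omega)\ne0$.

Suppose a conformal metric has $R\ne0$ and $R^{-1}\mathrm{Ric}<\frac12g$. By approximation we may take it smooth, and $R<0$ because $Y(g_0)<0$. Write its lift to $\Omega$ as $e^{2u}g_S$, and form $B[u]$ relative to $g_S$. By (1.3),
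$$B[u]<(\operatorname{tr}B[u])\,g_S. \tag{6.1}$$
That is, $B[u]$ has positive trace on every hyperplane.

For $\gamma\in\Gamma'$ we have $u(\gamma x)=u(x)-\log|\gamma'(x)|$. As $\gamma$ leaves every finite set, $|\gamma'|\to0$ locally uniformly on the domain of discontinuity. Since $\Omega/\Gamma'$ is compact, $u$ is proper and bounded below. These properties and (6.1) persist under small perturbations in the strong $C^2$ topology, so we may assume that $u$ is a Morse function.

At a critical point, $\nabla^2u=B[u]+\frac12g_S$ has positive trace on every hyperplane, so the index is at most $n-2$. Hence $\Omega$ has the homotopy type of a complex of dimension at most $n-2$. This contradicts $H_{n-1}(\Omega)\neq0$.

Finally, a conformal metric with $\sigma_2(A)>0$ would have $R<0$ and $\operatorname{tr}B>|B|$, which again gives (6.1). $\square$

We turn to the hypotheses. A viscosity solution is touched from above by a constant at its maximum point, so $\sigma_2(A_0)>0$ at that point. Thus there is no solution on the negative branch if $\sigma_2(A_0)\equiv0$.

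**Example 6.2** (The inequalities must be strict). Let $X^k$ denote a closed hyperbolic $k$-manifold. The product $S^1\times X^3$ has $R_0<0$ and $\sigma_2(A_0)\equiv0$, so Theorem A(i) fails for it. Part (ii) fails as well. Indeed, at a maximum point of $w$, (1.3) gives $\mathrm{Ric}_g\ge\mathrm{Ric}_0$, and $\mathrm{Ric}_0$ vanishes along the circle.

For $n\ge5$, take the product of $X^{n-2}$ with a closed surface of constant curvature $K$. Then $\sigma_2(A_0)$ is a constant depending continuously on $K$. It is positive when the product is Einstein, and negative when the product is scalar-flat. At some intermediate value we have $R_0<0$ and $\sigma_2(A_0)\equiv0$, and Theorem C(i) fails.

**Example 6.3** (For $n\ge5$, the set $M_+$ must be omitted). On the flat torus $\mathbb R^n/2\pi\mathbb Z^n$, let
$$\varphi=\cos x_1+\cos x_2+\cos(x_1+x_2),\qquad g_t=e^{2t\varphi}g_0.$$
The mean value of $\varphi\,\sigma_2(\nabla^2\varphi)$ is $\frac34$. By Lemma 1.2,
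$$\int\sigma_2(A_t)\,dv_t=\frac{n-4}4(2\pi)^nt^3+O(t^4),$$
which is positive for small $t>0$. Yet this conformal class contains the flat metric. It therefore contains neither a viscosity solution on the negative branch nor a metric whose scalar curvature vanishes nowhere. So Theorem A, with no condition beyond $\int\sigma_2>0$, does not extend to any higher dimension.
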